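\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}

\begin{document}

\title[Circles are optimal for circulation integrals]{Circles are optimal for the Bourgain--Brezis--Mironescu circulation inequality in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The circulation of a vector field along a closed curve of $\R^n$ is bounded by a constant times the length of the curve and the $L^n$ norm of the gradient of the field. Brezis and Van Schaftingen asked for the best constant and the optimal curves. We answer both questions in all sufficiently large dimensions: the optimal curves are exactly the round circles, and the constant is given by a one-dimensional variational problem. The proof uses the heat equation to span the curve by a surface in hyperbolic space, and then averages the field along the Gauss map of this surface.
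\end{abstract}
\maketitle

\section*{Introduction}

Several limiting Sobolev estimates that fail for general $L^1$ data are true for divergence-free data \cite{BB,BBM,VS1,VS2}. The basic example is due to Bourgain, Brezis and Mironescu \cite{BBM}. It reads
\begin{equation}\label{bbm}
\left|\int_\Gamma\varphi\cdot dx\right|\le S_n\,|\Gamma|\,\|\nabla\varphi\|_{L^n(\R^n)},
\end{equation}
where $\Gamma$ is a closed rectifiable curve of length $|\Gamma|$ in $\R^n$, $\varphi\in C^\infty_c(\R^n;\R^n)$, and matrices carry the Euclidean (Hilbert--Schmidt) norm. The best constant is
$$
S_n=\sup_\Gamma\frac{N(\Gamma)}{|\Gamma|},\qquad
N(\Gamma)=\sup\left\{\int_\Gamma\varphi\cdot dx,\;\;\|\nabla\varphi\|_{L^n}\le1\right\}.
$$
Brezis and Van Schaftingen \cite{BVS} raised the problem of finding $S_n$ and the curves that achieve it (see also \cite{VS2}). In the plane, Green's formula reduces the matter to the isoperimetric inequality. For $n\ge3$, $N(\Gamma)$ is governed by an $n$-Laplace system with a source on the curve. As far as we know, the value of $S_n$ has not been determined for any $n\ge 3$.

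We solve the problem when $n$ is large. Let $p=n/(n-1)$, let $\sigma=|S^{n-2}|$ be the area of the unit sphere of $\R^{n-1}$, and set
\begin{equation}\label{kappa}
\kappa_n=\frac{T^{1/p}}{(2\pi\sigma)^{1/n}},\qquad
T=\min_\psi\int_0^\infty\left(\psi'(\xi)^2+\frac{\psi(\xi)^2}{\sinh^2\xi}\right)^{p/2}\sinh\xi\,d\xi,
\end{equation}
where $\psi$ ranges over the bounded, locally Lipschitz functions on $(0,\infty)$ with $\psi(\infty)=1$.

\begin{theorem}\label{theorem1}
There is an integer $n_0$ such that $S_n=\kappa_n$ for every $n\ge n_0$. In these dimensions, a closed rectifiable curve of positive length satisfies $N(\Gamma)=S_n|\Gamma|$ if and only if it is a round circle, traversed one or several times in the same direction.
\end{theorem}

Smirnov's theorem \cite{Sm} implies that every finite divergence-free vector measure $B$ is a weak limit of finite sums $\sum\alpha_i\Gamma_i$ of closed curves, with $\alpha_i\ge0$ and $\limsup\sum\alpha_i|\Gamma_i|\le|B|(\R^n)$ (cf. \cite{BB,VS2}). So we also get the sharp form of the Bourgain--Brezis inequality:

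\begin{corollary}
For $n\ge n_0$, the best constant in
$$
\left|\int_{\R^n}\varphi\cdot dB\right|\le C\,|B|(\R^n)\,\|\nabla\varphi\|_{L^n},\qquad\nabla\cdot B=0,
$$
is $C=\kappa_n$.
\end{corollary}

The main step is a quantitative statement for curves that stay reasonably far from themselves. We write $|s-s'|$ for the distance in $\R/2\pi\mathbb Z$.

\begin{theorem}\label{theorem2}
There are absolute constants $n_1$ and $c>0$ with the following property. Let $n\ge n_1$ and let $\gamma:\R/2\pi\mathbb Z\to\R^n$ be a unit speed parametrization of $\Gamma$ such that
\begin{equation}\label{chordarc}
|s-s'|\le K|\gamma(s)-\gamma(s')|\quad\text{for all }s,s',\qquad K=n^4.
\end{equation}
Write $\gamma'=\sum_m c_me^{ims}$ and $\delta^2=\sum_{|m|\ge2}|c_m|^2$. Then
$$
N(\Gamma)\le\kappa_n|\Gamma|\left(1-\frac{c\,\delta^2}{n}\right).
$$
\end{theorem}

Notice that $\delta=0$ only for circles. Some condition like (\ref{chordarc}) is needed here, since a doubly covered circle is optimal and has $\delta=1$.

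\subsection*{Miscellaneous remarks}

\subsubsection*{Remark 1}
We have not computed $n_0$, and the problem remains open for $3\le n<n_0$. The lower bound $S_n\ge\kappa_n$ is proved below for every $n\ge3$. For $n=2$, formula (\ref{kappa}) gives the isoperimetric value $1/(2\sqrt\pi)$. As $n\to\infty$, we have $T=n+O(1)$, so that $S_n\sim n^{3/2}/\sqrt{2\pi e}$.

\subsubsection*{Remark 2}
The dimension enters through two small parameters. A typical normal direction sees only a fraction $1/(n-1)$ of the squared curvature of a surface. Moreover, superposing $K$ comparable densities changes their $L^p$ cost only by a factor $K^{1/(n-1)}$. We show that both losses are a small multiple of the gain provided by the heat equation. In particular they vanish for circles, which is why the result is exact for each large $n$.

\subsubsection*{Remark 3}
Several tools come from earlier work. The Fourier comparison with the circle goes back to Hurwitz's proof of the isoperimetric inequality. The linear heat equation for loops, regarded as divergence-free measures, is used in \cite{BD}. The Gauss map of hyperbolic surfaces with small curvature was studied by Uhlenbeck \cite{Uh} and Epstein \cite{Ep}, and Bishop \cite{Bi} related the curvature of such surfaces to square functions of their boundary. Cutting curves along short chords is the surgery of Hernandez and Spector \cite{HS}.

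\section{Closed curves and surfaces in hyperbolic space}

Throughout, $C$ and $c$ are positive constants that depend neither on $n$ nor on the curve, and $\approx$ means equality up to such factors.

\subsection{Endpoints of geodesics}

Let $\HH^{n+1}=\R^n\times(0,\infty)$ be the upper half-space. Tangent vectors are always written in the hyperbolic orthonormal frame parallel to the axes. The geodesic issued from $Q=(Y,h)$ in the direction $\omega=(\omega',\omega_{n+1})\in S^n$ ends at
\begin{equation}\label{endpoint}
x(Q,\omega)=Y+\frac{h\,\omega'}{1-\omega_{n+1}}\in\R^n\cup\{\infty\}.
\end{equation}
The map $\omega\mapsto x$ is conformal, with
$$
|d\omega|=k\,|dx|,\qquad k=k_Q(x)=\frac{2h}{h^2+|x-Y|^2}.
$$
We recall three standard facts.

First, $-\log k_Q(x)$ is a Busemann function of $Q$, with gradient $-\omega$. It is $1$-Lipschitz, and the Hessian of $1/k$ is $1/k$ times the metric. If $Q'$ lies at distance $d$ from $Q$, in a direction making the angle $\vartheta$ with $\omega$, then
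\begin{equation}\label{ratio}
k_{Q'}(x)/k_Q(x)=(\cosh d-\sinh d\cos\vartheta)^{-1}.
\end{equation}

Second, let $Q$ move with velocity $V$ and let $\omega$ have covariant derivative $\dot\omega$. By the Jacobi equation, the velocity of $x(Q,\omega)$ is the image of
\begin{equation}\label{jacobi}
V-(V\cdot\omega)\omega+\dot\omega
\end{equation}
under the differential of $\omega\mapsto x$.

Third, consider an immersed two-dimensional surface, with second fundamental form $A$ and shape operators $A_\omega$. Its \emph{Gauss map} is the restriction of (\ref{endpoint}) to the unit normal bundle, whose fibres are $(n-2)$-spheres. If $\omega$ is parallel for the normal connection, (\ref{jacobi}) becomes $(I-A_\omega)V$. The Jacobian of the Gauss map is therefore
\begin{equation}\label{jacobian}
k^{-n}\,|\det(I-A_\omega)|.
\end{equation}
Also, $x$ is the endpoint of a normal at $Q$ exactly when $Q$ is a critical point of $1/k$ on the surface. Along every unit speed geodesic of the surface,
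\begin{equation}\label{convex}
(1/k)''\ge(1-|A|)/k.
\end{equation}

\subsection{The circle}

We describe $z\in\HH^2$ by polar coordinates $(\xi,s)$, with metric $d\xi^2+\sinh^2\xi\,ds^2$, and we set
$$
y=\tanh\xi,\qquad h=\frac1{\cosh\xi},\qquad dz=\sinh\xi\,d\xi\,ds=h^{-2}\,dh\,ds.
$$
If $\gamma_0$ is a unit circle centred at the origin, then $P_0(z)=(y\gamma_0(s),h)$ is an isometric, totally geodesic embedding. Its Gauss map is a conformal diffeomorphism from $\HH^2\times S^{n-2}$ onto the complement of the circle in $\R^n\cup\{\infty\}$.

Let $t(\xi)$ be a solution on $(0,\infty)$ of
\begin{equation}\label{riccati}
\frac{1+(p-1)t^2}{1+t^2}\;t'\sinh\xi=1-(2-p)t\cosh\xi-(p-1)t^2,\qquad h\le t\le1.
\end{equation}
[The right-hand side is nonpositive at $t=1$ and nonnegative at $t=h$, and $h$ decreases. So the region $h\le t\le1$ is forward invariant, and we take a limit of the solutions with $t(1/i)=1$ as $i\to\infty$.] We define
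$$
\psi=\exp\left(-\int_\xi^\infty\frac t{\sinh}\right),\qquad
a=\frac{\psi\sqrt{1+t^2}}{\sinh\xi},\qquad W=a^p\sinh\xi.
$$
The bounds on $t$ give $\tanh(\xi/2)\le\psi\le y$, and hence
\begin{equation}\label{weights}
h/2\le a\le2h,\qquad yh^{p-1}/4\le W\le4yh^{p-1}.
\end{equation}
By logarithmic differentiation and (\ref{riccati}), the function $F=a^{p-1}t\sinh\xi/\sqrt{1+t^2}$ satisfies $F'=F/(t\sinh\xi)$. Thus
$$
F(0)=0,\qquad F'^2+\frac{F^2}{\sinh^2\xi}=a^{2(p-1)},\qquad(F\psi)'=W,\qquad F(\infty)=\int_0^\infty W.
$$
For any competitor $\tilde\psi$ in (\ref{kappa}), we apply the Cauchy--Schwarz and H\"older inequalities to $F(\infty)=\int(F\tilde\psi)'$. This shows that $\psi$ is a minimizer, so that $T=\int_0^\infty W$. The lower bound on $\psi$ and the competitor $\tanh\xi$ give $T=n+O(1)$. In particular $\kappa_n\approx n^{3/2}$.

We now transport the field $F(\xi)\gamma_0'(s)$ to $\R^n$ by the Gauss map. The resulting field $\varphi$ is continuous, vanishes at infinity, and equals $T\gamma_0'$ on the circle. By conformal invariance,
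$$
\int_{\R^n}|\nabla\varphi|^n=\sigma\int_{\HH^2}a^p\,dz=2\pi\sigma T.
$$
The circle has codimension at least two, so it is removable for $W^{1,n}$. After truncation and mollification, we obtain
\begin{equation}\label{lower}
N(\gamma_0)\ge2\pi T(2\pi\sigma T)^{-1/n}=2\pi\kappa_n.
\end{equation}

\subsection{A surface generated by the heat equation}

Let $\gamma$ be as in Theorem \ref{theorem2}, translated so as to have mean zero. We denote by $\langle\cdot\rangle$ the mean in $s$, and we set $\|\cdot\|^2=\langle|\cdot|^2\rangle$. Let $\gamma_1$ be the part of $\gamma$ made of the modes $m=\pm1$. Since $|\gamma'|=1$, the Fourier coefficients of $|\gamma_1'|^2-1$ are $O(\delta)$. So $\gamma_1$ is within $C\delta$, in $C^1$, of a unit circle $\gamma_0$ centred at the origin.

We run the heat equation, rescaled so as to leave $\gamma_1$ fixed:
$$
g(\xi,\cdot)=e^{\tau(\partial_s^2+1)}\gamma,\qquad\tau=\frac{\lambda^2}{\sinh^2\xi},\qquad v=\sinh\xi\;\partial_\xi g.
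$$
Here $\lambda\in(0,1)$ is an absolute constant, to be fixed shortly. Until then, $C$ does not depend on $\lambda$. We introduce the maps
$$
P=(Y,h)=(yg,h):\HH^2\to\HH^{n+1},\qquad\Psi=\psi g:\HH^2\to\R^n,
$$
and the tensor
$$
M=\frac{\Psi_s\otimes P_\xi-\Psi_\xi\otimes P_s}{\sinh\xi}.
$$
We have $P_\xi=(hg+v,-y)$, $P_s=\sinh\xi\,(g_s,0)$ and $\Psi_\xi=\psi(tg+v)/\sinh\xi$. Therefore
\begin{equation}\label{mu}
|M|=a\mu,\qquad(1+t^2)\mu^2=y^2|g_s|^2+|g_s\otimes(hg+v)-(tg+v)\otimes g_s|^2.
\end{equation}
For a circle, $\mu=1$. In general, we measure the gain by
$$
G(\xi)=1-\|g_s\|^2=\sum_{|m|\ge2}|c_m|^2(1-e^{-2x_m}),\qquad x_m=(m^2-1)\tau,
$$
$$
D=G+t^2\delta^2,\qquad\DD=\int_0^\infty WD\,d\xi\ge\delta^2/12.
$$

At each point, let $e_2=g_s/|g_s|$ (or $e_2=\gamma_0'$ if $g_s=0$). Let $e_1$ be the image of $\gamma_0(s)$ under a plane rotation taking $\gamma_0'(s)$ to $e_2$. The pair $(e_1,e_2)$ is orthonormal and $|e_1-\gamma_0|\le2|g_s-\gamma_0'|$. Hence
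\begin{equation}\label{frame}
\|g-e_1\|\le C\delta,\qquad\|g_s-e_2\|^2\le\|g_s-\gamma'\|^2\le G.
\end{equation}
Expanding the square in (\ref{mu}), and using $h\le t$ and $e_2\cdot g=e_2\cdot(g-e_1)$, we get
$$
(1+t^2)\mu^2\le|g_s|^2H,\qquad H=y^2+|hg+v|^2+|tg+v|^2+4t|g-e_1||v|.
$$
Now $\|\gamma_1\|^2=1-\delta^2$ and $\|g-\gamma_1\|\le\delta/2$, while $g-\gamma_1$ and $v$ are orthogonal to $\gamma_1$. So $\langle H\rangle\le1+t^2-t^2\delta^2/4+C\|v\|^2$, and
\begin{equation}\label{meanmu}
\langle\mu\rangle\le\frac12\left(\|g_s\|^2+\frac{\langle H\rangle}{1+t^2}\right)\le1-\frac G2-\frac{t^2\delta^2}{16}+C\|v\|^2.
\end{equation}
Since $2xe^{-2x}\le1-e^{-2x}$, we have
\begin{equation}\label{v}
\|v\|^2=4\cosh^2\xi\sum_{|m|\ge2}\frac{|c_m|^2}{m^2}\,x_m^2e^{-2x_m}\le2\lambda^2\coth^2\xi\;G.
\end{equation}
For small $\lambda$, this gives $\langle\mu\rangle\le1-D/16$ when $\xi\ge\sqrt\lambda$. On $(0,\sqrt\lambda)$, we use instead $\|v\|^2\le C\delta^2$ and $\int_0^{\sqrt\lambda}W\le2\lambda$. We can thus fix $\lambda$, once and for all, so that
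\begin{equation}\label{gain}
\int_{\HH^2}a^p\mu\,dz\le2\pi\left(T-\frac{\DD}{32}\right).
\end{equation}
From now on, constants may depend on this $\lambda$. In particular,
\begin{equation}\label{GG}
G\approx\GG(h),\qquad\text{where }\;\GG(r)=\sum_{|m|\ge2}|c_m|^2\min(1,m^2r^2).
\end{equation}

Let $j$ be the hyperbolic area Jacobian of $P$. We measure how far $P$ is from a totally geodesic isometry by
$$
\beta=|dP^{\rm T}dP-I|+|\nabla dP|,
$$
where $\nabla dP$ is the covariant Hessian. The map $P$ is smooth, and routine estimates (given in Appendix 1) show that
\begin{equation}\label{pointwise}
|Y-\gamma(s)|+|\nabla\Psi|\le Ch,\qquad\mu+|dP|+\beta+{\rm Lip}\,\beta\le C,
\end{equation}
\begin{equation}\label{means}
\langle\beta^2\rangle\le CG,\qquad\langle\mu-j\rangle\le CD,\qquad\langle(\mu-j)^2\rangle\le CD.
\end{equation}

\subsection{The part of the surface where the Gauss map is one-to-one}

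We fix $\eta\in(0,1/10)$ so small that $\beta\le\eta$ implies $|A|\le1/10$. Suppose that $\xi\ge2$ and $\beta(z)\le\eta$. The tangent plane then contains the unit vector $P_\xi/|P_\xi|$, whose vertical component exceeds $9/10$ in size. So unit normals satisfy $|\omega_{n+1}|\le1/2$. By (\ref{endpoint}) and (\ref{pointwise}), there is $C_1\ge20$ such that the endpoint $x$ of any such normal satisfies
\begin{equation}\label{near}
|x-\gamma(s)|\le C_1h.
\end{equation}
We may also assume that $|Y-\gamma(s)|\le C_1h$ everywhere. We set
$$
\theta=(2+4C_1^2)^{-1},\qquad R=8C_1+\log(2/\theta).
$$
We call $z=(\xi,s)$ \emph{good} if
\\
{\bf(i)} $\beta\le\eta$ on the ball $B(z,4R)$ of $\HH^2$;
\\
{\bf(ii)} $|\gamma(s')-\gamma(s)|\le2C_1h$ implies $|s'-s|\le8C_1h$.

We claim that \emph{two normals at good points never share an endpoint $x\in\R^n$}. Suppose that this happens at $z\ne z'=(\xi',s')$, with $h'\le h$. Then $|s-s'|\le8C_1h$. This follows from (\ref{near}) and (ii) if $\xi\ge2$, and is trivial otherwise. Let $z''$ be the point with angle $s'$ and height $h''=\max(h',\theta h)$. It is different from $z$ and lies within distance $R$ of it.

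By (i), $z$ and $z''$ are joined in $B(z,4R)$ by a geodesic of the induced metric. The function $1/k$ is critical at $z$. By (\ref{convex}), it is strictly larger at $z''$ and is not critical there. If $z''=z'$, this is a contradiction. Otherwise $h'<\theta h$, and (\ref{near}) at $z'$ gives $|x-Y(z'')|\le2C_1\theta h$. Then
$$
k_{P(z'')}(x)\ge\frac2{(1+4C_1^2)\theta h}>\frac2h\ge k_{P(z)}(x),
$$
which is again a contradiction. The claim is proved.

Let $\chi(z)$ be the minimum of $1$ and the distance from $z$ to the points that are not good. We now show that
\begin{equation}\label{bad}
\int_{\{\chi<1\}}h^p\,dz\le C\,\DD\log n.
\end{equation}
Suppose first that $z$ is within distance $1$ of a point where (i) fails. Since $\beta$ is Lipschitz, $\int_{B(z,4R+2)}\beta^2\ge c$. On this ball, $h$ varies by a bounded factor. By Fubini's theorem, (\ref{weights}) and (\ref{means}), such points contribute at most $C\int h^p\beta^2dz\le C\DD$.

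Suppose next that $z=(\xi,s)$ is within distance $1$ of a point where (ii) fails. By (\ref{chordarc}), there is a power of two $r$, with $h\le r\le C\min(1,Kh)$, such that $[s-r,s+r]$ contains an arc of length $\rho\ge cr$ whose chord is at most $\rho/4$. For a given $r$, we claim that these $s$ form a set of measure at most $C\GG(r)$.

Indeed, the mean of $|\gamma'(s_1)-\gamma'(s_2)|^2$ over pairs of points of this arc is at least $1$. If $r$ is less than a small constant $r_0$, the oscillation of $\gamma_1'$ is negligible, and $w=\gamma'-\gamma_1'$ satisfies
$$
r^{-2}\iint_{[-r,r]^2}|w(s+s_1)-w(s+s_2)|^2ds_1ds_2\ge c.
$$
By Parseval's identity, the mean in $s$ of the left-hand side is at most $C\GG(r)$. If $r\ge r_0$, we compare with $\gamma_0$, whose corresponding chord is at least $2\rho/\pi$. Such an arc can then exist only if $\delta\ge c$, in which case $\GG(r)\ge c$.

Since $h^pdz=h^{p-2}dh\,ds$, the points of the second kind contribute at most
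$$
C\log K\sum_{r\le C}r^{p-1}\GG(r)\le C\log K\int_0^1h^{p-2}\GG(h)\,dh\le C\DD\log n,
$$
where the sum is over powers of two and we have used (\ref{GG}). This proves (\ref{bad}).

\section{The sharp circulation inequality}

We keep the same curve and fix $\varphi\in C_c^\infty(\R^n;\R^n)$. At the point $P(z)$, let $\E$ denote the mean over all unit vectors $\omega$, and let $\E^\perp$ denote the mean over the unit normals. Functions of $x$ are evaluated at $x(P(z),\omega)$. We extend $\varphi$ to the surface by
$$
u(z)=\chi\,\E^\perp\varphi+(1-\chi)\,\E\varphi.
$$
This function is locally Lipschitz. As $\xi\to\infty$, it tends uniformly to $\varphi(\gamma(s))$, by (\ref{pointwise}) and (\ref{near}), while $\Psi_s\to\gamma'$ in $L^2$. Stokes' formula gives
\begin{equation}\label{stokes}
\int_\Gamma\varphi\cdot dx=\lim_{X\to\infty}\int_0^X\!\!\int_0^{2\pi}(u_\xi\cdot\Psi_s-u_s\cdot\Psi_\xi)\,ds\,d\xi.
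\end{equation}
The two means are differentiated with (\ref{jacobi}). For the term containing $\nabla\chi$, we need their difference. Let $\alpha\in[0,\pi/2]$ be the angle between $\omega$ and the normal space. Under $\E$, it has density $(n-1)\sin\alpha\cos^{n-2}\alpha$ and tail $\cos^{n-1}\alpha$. Integrating along the great circles that leave the normal sphere orthogonally, we find
$$
|\E\varphi-\E^\perp\varphi|\le\E\left[\frac{\cot\alpha}{n-1}\,k^{-1}|\nabla\varphi|\right].
$$
We now change variables from $\omega$ to $x$. For the normal means, we use (\ref{jacobian}) and the injectivity of the Gauss map over $\{\chi>0\}$. We deduce from (\ref{stokes}) that
$$
\int_\Gamma\varphi\cdot dx\le\int_{\R^n}f|\nabla\varphi|,\qquad f=f_1+f_2+f_3,
$$
where
$$
f_1(x)=\frac{\chi\,k^{n-1}|M(I-A_\omega)|}{\sigma\,j\det(I-A_\omega)}
$$
if $x$ is the endpoint of a normal $\omega$ at a point where $\chi>0$, $f_1(x)=0$ otherwise, and
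$$
f_2(x)=\int_{\HH^2}(1-\chi)|M|\frac{k^{n-1}}{|S^n|}\,dz,\qquad
f_3(x)=\int_{\{0<\chi<1\}}|\nabla\Psi|\,\frac{\cot\alpha}{n-1}\,\frac{k^{n-1}}{|S^n|}\,dz.
$$
These densities do not depend on $\varphi$. By H\"older's inequality and convexity,
\begin{equation}\label{split}
N(\Gamma)^p\le\int f^p\le\int f_1^p+p\int(f_2+f_3)f^{p-1}.
\end{equation}

\subsection*{The main term}
Since $(n-1)p=n$, the powers of $k$ cancel:
$$
\sigma^{p-1}\int f_1^p=\int\chi^pj^{1-p}\,\E^\perp\left[|M(I-A_\omega)|^p\det(I-A_\omega)^{1-p}\right]dz.
$$
We expand the bracket to second order in $A_\omega$. The linear term is odd in $\omega$, and $\E^\perp|A_\omega|^2=|A|^2/(n-1)$. So the mean is at most $|M|^p(1+C\beta^2/n)$. By concavity,
$$
\mu^pj^{1-p}\le\mu+\frac1{n-1}\left(\mu-j+\frac{(\mu-j)^2}j\right).
$$
We have $j\ge1/2$ where $\chi>0$, and $\chi(\mu-j)\le\mu-j+C(1-\chi)$ everywhere. Thus (\ref{means}) and (\ref{bad}) yield
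\begin{equation}\label{f1}
\sigma^{p-1}\int f_1^p\le\int\chi\,a^p\mu\,dz+\frac{C\log n}n\,\DD.
\end{equation}

\subsection*{The overlaps}
All three densities are controlled by a single potential:
\begin{equation}\label{U}
f\le\frac{Cn^2}\sigma\,U,\qquad U(x)=\int_{\HH^2}h\,k_{P(z)}(x)^{n-1}dz.
\end{equation}
For $f_2$, this is clear, since $|M|\le Ch$ and $|S^n|=2\pi\sigma/(n-1)$. For $f_1$, we use that $P$ is Lipschitz, so that $hk^{n-1}$ varies by a bounded factor on each ball of radius $1/n$.

For $f_3$, we cover $\{\chi>0\}$ by such balls, with good centres and bounded overlap. On the surface, the gradient of $1/k$ has length $\sin\alpha/k$. By (\ref{convex}), we get
$$
\sin\alpha(z)+\sin\alpha(z')\ge c\,{\rm dist}(z,z')
$$
on each closed ball. Choosing for $z'$ a minimum point of $\alpha$, we see that the mean of $\cot\alpha$ on the ball is at most $Cn$. This proves (\ref{U}).

At a given $z$, we set $Z=U/(hk^{n-1})$, viewed as a function of $\omega$. It follows from (\ref{chordarc}) (see Appendix 2) that, for large $n$ and every $z$,
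\begin{equation}\label{Z}
\E Z^{1/2}\le CK.
\end{equation}
By Jensen's inequality, $\E Z^{p-1}\le1+C(\log n)/n$ and $\E Z^{3(p-1)}\le C$. On the other hand, (\ref{U}) and (\ref{weights}) give
$$
\sigma^{p-1}k^{-1}f^{p-1}\le(Cn^2aZ)^{p-1}.
$$
Changing variables back from $x$ to $\omega$, we obtain
\begin{equation}\label{f2}
\sigma^{p-1}p\int f_2f^{p-1}\le\left(1+\frac{C\log n}n\right)\int(1-\chi)\,a^p\mu\,dz.
\end{equation}
The density of $\alpha$ gives $\E\cot^{3/2}\alpha\le Cn^{3/4}$. So H\"older's inequality, with exponents $3/2$ and $3$, leads to
\begin{equation}\label{f3}
\sigma^{p-1}p\int f_3f^{p-1}\le\frac C{\sqrt n}\int_{\{\chi<1\}}h^p\,dz.
\end{equation}

\subsection{Proof of Theorem \ref{theorem2}}

We insert (\ref{f1}), (\ref{f2}) and (\ref{f3}) in (\ref{split}), and then use (\ref{gain}) and (\ref{bad}). This gives
$$
\sigma^{p-1}N(\Gamma)^p\le2\pi T-\left(\frac\pi{16}-\frac{C\log n}{\sqrt n}\right)\DD.
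$$
For large $n$, the right-hand side is at most $2\pi T-c\delta^2$. Since $\sigma^{p-1}(2\pi\kappa_n)^p=2\pi T$ and $T\le Cn$, the theorem follows.

\subsection{Proof of Theorem \ref{theorem1}}

We maximize the ratio $N(\Gamma)/|\Gamma|$ in a compact class of curves, and show that some maximizer satisfies (\ref{chordarc}). The ratio is invariant under translations and dilations.

\subsubsection*{Averages on balls}
Let $\|\nabla\varphi\|_{L^n}\le1$ and let $\varphi_r(x)$ be the mean of $\varphi$ on $B(x,r)$. Then $\|\nabla\varphi_r\|_{L^n}\le1$. Since $|B(0,1)|^{-1/n}\le C\sqrt n$,
\begin{equation}\label{moll}
|\partial_r\varphi_r(x)|+|\nabla\varphi_r(x)|\le\frac{C\sqrt n}r\,\|\nabla\varphi\|_{L^n(B(x,r))}.
\end{equation}
Suppose that the length of $\Gamma$ in any ball of radius $\rho$ is at most $\Theta\rho$. We integrate (\ref{moll}) along $\Gamma$, use H\"older's inequality and Fubini's theorem, and then integrate in the radius:
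\begin{equation}\label{tail}
\int_\Gamma|\varphi-\varphi_r|\,ds\le Cn^{3/2}|\Gamma|\left(\frac{\Theta r}{|\Gamma|}\right)^{1/n}.
\end{equation}

\subsubsection*{Curves of bounded total curvature}
For $2\pi\le\Lambda\le\infty$, let $\mathcal C_\Lambda$ be the class of closed rectifiable curves of total curvature at most $\Lambda$. The total curvature is the supremum of those of the inscribed polygons \cite{Mi}. So it does not increase when an arc is replaced by its chord. Let $S$ be the supremum of the ratio on $\mathcal C_\Lambda$. By (\ref{bbm}) and (\ref{lower}), we have $\kappa_n\le S<\infty$.

If $\Lambda<\infty$, then $S$ is attained. Indeed, by Helly's theorem, the unit speed curves of $\mathcal C_\Lambda$ with length $2\pi$ and mean zero form a compact subset of $W^{1,1}$. Each of them consists of at most $C\Lambda$ arcs along which the tangent stays within $\pi/3$ of a fixed direction. So we may take $\Theta=C\Lambda$. Then (\ref{moll}) and (\ref{tail}) show that $N$ is continuous on this set.

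\subsubsection*{Cutting a maximizer}
Let $\Lambda\le\infty$ and let $\Gamma\in\mathcal C_\Lambda$, of length $L$, satisfy $N(\Gamma)=SL$. We identify curves with vector measures. Consider an arc of length $\ell$ whose chord has length $\varepsilon\ell$. We close this arc and its complement with the chord. This gives $\Gamma=\Gamma_1+\Gamma_2$, with $\Gamma_i\in\mathcal C_\Lambda$ of lengths $L_1=(1+\varepsilon)\ell$ and $L_2=L-(1-\varepsilon)\ell$. Since $N(\Gamma_2)\le SL_2$, the triangle inequality yields
$$
N(\Gamma_1)\ge S(1-\varepsilon)\ell,\qquad
N\left(\frac\Gamma L+\frac{\Gamma_1}{L_1}\right)\ge S\left(1+\frac{L-L_2}{L_1}\right)=\frac{2S}{1+\varepsilon}.
$$
For $1<p\le2$, the space $L^p$ satisfies \cite{BCL}
$$
\|f+f'\|_{L^p}^2+(p-1)\|f-f'\|_{L^p}^2\le2\|f\|_{L^p}^2+2\|f'\|_{L^p}^2.
$$
This extends to vector-valued functions, because Euclidean spaces embed isometrically in $L^p$. It also passes to quotients. By the Hahn--Banach theorem, $N$ is such a quotient norm. Both $\Gamma/L$ and $\Gamma_1/L_1$ have norm at most $S$, so
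\begin{equation}\label{close}
N\left(\frac{\Gamma_1}{L_1}-\frac\Gamma L\right)\le S\sqrt{8n\varepsilon}.
\end{equation}

Let us fix a test field with $\|\nabla\varphi\|_{L^n}\le1$ and $\int_\Gamma\varphi\cdot dx\ge3SL/4$. If $\varepsilon\le1/(128n)$, then (\ref{close}) gives
$$
SL_1/2\le\int_{\Gamma_1}\varphi\cdot dx\le\|\nabla\varphi\|_{L^\infty}L_1^2.
$$
So \emph{the lengths of the arcs with $\varepsilon\le1/(128n)$ are bounded away from zero}. In particular, there is a shortest nontrivial arc with equal endpoints, possibly $\Gamma$ itself. It is a simple closed curve $\Gamma_*$. By (\ref{close}),
\begin{equation}\label{simple}
\Gamma_*/|\Gamma_*|=\Gamma/|\Gamma|,
\end{equation}
so $\Gamma_*$ is a maximizer too.

\subsubsection*{Simple maximizers satisfy (\ref{chordarc})}
Assume now that the maximizer $\Gamma$ is simple. Let $\varepsilon$ be the infimum of the ratio of chord to length, over the arcs of length at most $L/2$. Suppose that $\varepsilon<n^{-4}$, with $n$ large. By the previous step, the infimum is attained by an arc $J$ of some length $\ell$, and so $\varepsilon>0$. We may take $\Theta=6/\varepsilon$ for the corresponding curve $\Gamma_1$.

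Choose $\varphi$ with $\|\nabla\varphi\|_{L^n}\le1$ and $\int_{\Gamma_1}\varphi\cdot dx\ge S\ell/2$. Take $r=\varepsilon^{n+1}\ell$ and $x_0\in J$. By (\ref{moll}),
$$
|\varphi_r-\varphi_r(x_0)|\le b:=Cn^{3/2}\log(1/\varepsilon)\qquad\text{on }B(x_0,2\ell).
$$
Let $J'$ be $J$ with a piece of length $\sqrt\varepsilon\,\ell$ removed at each end. By the definition of $\varepsilon$, the distance from $J'$ to $\Gamma\setminus J$ is at least $\rho=\varepsilon^{3/2}\ell$. So the Lipschitz field
$$
\Phi=\left(1-{\rm dist}(\cdot,J')/\rho\right)_+\,(\varphi_r-\varphi_r(x_0))
$$
vanishes on $\Gamma\setminus J$. Its support is covered by at most $2\ell/\rho$ balls of radius $2\rho$, whence
$$
\|\nabla\Phi\|_{L^n}\le1+Cb\,n^{-1/2}\varepsilon^{-3/(2n)}.
$$
We test (\ref{close}) with $\Phi$. Since $1/L_1-1/L\ge1/(3L_1)$, we get
$$
\left|\int_J\Phi\cdot dx\right|\le C\ell\left(S\sqrt{n\varepsilon}\,\|\nabla\Phi\|_{L^n}+b\varepsilon\right).
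$$
On the other hand, constants have no circulation along $\Gamma_1$, and (\ref{tail}) gives
$$
\frac{S\ell}2\le\int_{\Gamma_1}\varphi\cdot dx\le\int_J\Phi\cdot dx+Cb\sqrt\varepsilon\,\ell+Cn^{3/2}\varepsilon\ell.
$$
As $S\ge cn^{3/2}$, these estimates imply
$$
1\le Cn^{3/2}\,\varepsilon^{\frac12-\frac3{2n}}\log(1/\varepsilon).
$$
For $n\ge30$ and $\varepsilon<n^{-4}$, the right-hand side is at most $Cn^{3/2}\varepsilon^{2/5}\le Cn^{-1/10}$. This is impossible for large $n$. So $\Gamma$, rescaled to length $2\pi$, satisfies (\ref{chordarc}). Notice that the threshold on $n$ does not depend on $\Lambda$.

\subsubsection*{Conclusion}
Let $n$ be large and let $\Gamma$ be a maximizer in $\mathcal C_\Lambda$. Theorem \ref{theorem2} applies to $\Gamma_*$. Since $S\ge\kappa_n$, it shows that $S=\kappa_n$ and that $\Gamma_*$ is a circle.

Maximizers exist for every finite $\Lambda$, so (\ref{bbm}) holds with the constant $\kappa_n$ for all closed polygons. By approximation with inscribed polygons, it holds for all closed rectifiable curves. Together with (\ref{lower}), this proves that $S_n=\kappa_n$ and that circles, with any multiplicity, are optimal.

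Conversely, an optimal curve $\Gamma$ is a maximizer in $\mathcal C_\infty$. So (\ref{simple}) holds with a circle $\Gamma_*$. We test (\ref{simple}) with a continuous field that equals the unit tangent on $\Gamma_*$ and has norm less than $1$ elsewhere. This shows that $\Gamma$ runs along $\Gamma_*$ in the positive direction, and the proof is complete.

\section{Appendix 1: verification of (\ref{pointwise}) and (\ref{means})}

Consider first the disc $\xi\le2$. The functions $e^{-x_m}e^{ims}$, $|m|\ge2$, vanish to infinite order at the origin, and their $C^3$ norms are summable in $m$. The map $y(\gamma_1-\gamma_0)$ is linear in $(y\cos s,y\sin s)$. So $P$ is smooth and $\|P-P_0\|_{C^3}\le C\delta$ on this disc. Also, $g$, $g_s$ and $v$ are bounded there. This gives (\ref{pointwise}) and $\beta^2\le C\delta^2\le CG$ for $\xi\le2$.

For $\xi\ge1$, we have $\tau\approx h^2$ and $\partial_\xi g=-2\tau\coth\xi\,(g_{ss}+g)$. Since $|\gamma'|=1$, the heat kernel bounds give $|g-\gamma|\le Ch$ and $|\partial_s^lg|\le C_lh^{1-l}$ for $l\ge1$. So $v$ is bounded, as well as the vectors
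$$
h^{l-1}\partial_\xi^i\partial_s^lY,\qquad1\le i+l\le3.
$$
Horizontal translations and dilations are isometries of $\HH^{n+1}$. Hence these vectors control the covariant derivatives of $P$ up to order three, and (\ref{pointwise}) follows.

For the same reason, $\beta(z)$ is a function of those vectors with $i+l\le2$, and this function is uniformly Lipschitz on bounded sets. It vanishes when $g$ is replaced by the unit circle with position $e_1$ and velocity $e_2$ at the parameter $s$. Since $y'$ and $y''$ are $O(h^2)$, the comparison with this circle gives
$$
\beta\le C\left(|g_s-e_2|+h|g-e_1|+h|g_{ss}+g|+|g_{s\xi}|+\frac{|g_\xi|+|g_{\xi\xi}|}h\right).
$$
The first two terms are controlled by (\ref{frame}), because $h^2\delta^2\le CG$. The others contain only modes $|m|\ge2$, with coefficients at most $C|c_m|\min(1,|m|h)$. Thus $\langle\beta^2\rangle\le CG$, by (\ref{GG}).

We turn to $\mu$ and $j$, for any $\xi$. By (\ref{mu}), $\mu$ is a Lipschitz function of $(g_s,tg,v)$ on bounded sets, and it equals $1$ at $(e_2,te_1,0)$. By (\ref{v}), $\|v\|^2\le CG$. So (\ref{frame}) and (\ref{meanmu}) give
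$$
\langle(\mu-1)^2\rangle\le CD,\qquad\langle\mu\rangle\le1+CD.
$$
Finally, $|j-1|\le C\beta$ and $j\ge\frac12|dP|^2-C\beta^2$, while
$$
\langle|dP|^2\rangle=y^2+\|hg+v\|^2+\|g_s\|^2\ge2-h^2\delta^2-G.
$$
Hence $\langle j\rangle\ge1-CD$ and $\langle(j-1)^2\rangle\le CD$, and we obtain (\ref{means}).

\section{Appendix 2: verification of (\ref{Z})}

We fix $z$ and set $d(z')={\rm dist}(P(z),P(z'))$. With primes denoting values at $z'$,
$$
Z=\int_{\HH^2}\frac{h'}h\left(\frac{k'}k\right)^{n-1}dz'.
$$
If $d(z')\le d$, then $e^{-d}\le h'/h\le e^d$ and $|Y'-Y|\le e^dh$. By (\ref{pointwise}) and (\ref{chordarc}), $|s'-s|\le CKe^dh$. Therefore
\begin{equation}\label{area}
\text{the set }\{z':d(z')\le d\}\text{ has area at most }CKe^{2d}.
\end{equation}
We write $Z=Z_0+Z_1$, where $Z_0$ comes from $\{d(z')\le d_0\}$ and $d_0$ is a large absolute constant. By a change of variables, $\E(k'/k)^n=1$. So $\E Z_0\le CKe^{3d_0}$.

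For $Z_1$, we cover $\{d(z')>d_0\}$ by unit balls whose centres $z_i$ lie in this set and are $1$-separated. Let $d_i=d(z_i)$ and $k_i=k_{P(z_i)}$. By (\ref{area}), at most $CKe^{2d}$ of the centres satisfy $d_i\le d$. Since $P$ and $\log k$ are Lipschitz,
$$
Z_1^{1/2}\le C^n\sum_ie^{d_i/2}(k_i/k)^{(n-1)/2}.
$$
We parametrize $x$ by the unit vectors at the midpoint of $P(z)$ and $P(z_i)$, and we use (\ref{ratio}):
$$
\E(k_i/k)^{n/2}=\frac1{|S^n|}\int_{\R^n}(kk_i)^{n/2}dx
=\frac1{|S^n|}\int_{S^n}\left(1+\sinh^2\frac{d_i}2\,\sin^2\vartheta\right)^{-n/2}d\omega.
$$
The mean of $\sin^{-n/2}\vartheta$ on $S^n$ is at most $C\sqrt n$. So the last expression is at most $C^ne^{-nd_i/4}$. By Jensen's inequality,
$$
\E Z_1^{1/2}\le C^nK\sum_{l\ge d_0-1}\exp\left(\frac{5l}2-\frac{(n-1)l}4\right).
$$
For $n\ge30$, this is at most $K$ if $d_0$ is a sufficiently large absolute constant. This proves (\ref{Z}).

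\end{document}
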